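# Stable Collapse to a Point Mass for the Compressible Euler–Poisson Equations with General Pressure Laws and Spherical Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study concentration of mass for the three-dimensional compressible Euler–Poisson equations with gravitational potential. The pressure law is general and behaves like $\rho^\gamma$, $1<\gamma\le\frac43$, at high density; the white dwarf law is included. We prove complete collapse for an open set of spherically symmetric initial data with a vacuum cavity, namely thin shells. The data need only be bounded and measurable, and every entropy solution concentrates its whole mass at the origin in finite time. The radius, thickness, and density of the shell obey universal laws. In particular, the density grows like $(T-t)^{-8/(3\gamma)}$, which is faster than the self-similar rate if $\gamma<\frac43$. The stability comes from shock dissipation. The main ingredient is a Liouville theorem, which states that a planar self-gravitating gas cannot keep oscillating at high Mach number without losing energy.

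## 1. Introduction

We consider the compressible Euler–Poisson equations of a gaseous star in $\mathbb R^3$:
$$
\partial_t\rho+\nabla\cdot(\rho\mathbf u)=0,\qquad
\partial_t(\rho\mathbf u)+\nabla\cdot(\rho\mathbf u\otimes\mathbf u)+\nabla P(\rho)+\rho\nabla\Phi=0,\qquad
\Delta\Phi=\rho. \tag{1.1}
$$
The pressure belongs to the class of Chen–Huang–Li–Wang–Wang [4]:

* **(P1)** $P\in C^1([0,\infty))\cap C^4((0,\infty))$, with $P'>0$ and $2P'+\rho P''>0$ for $\rho>0$.
* **(P2)** For small $\rho$, $P=\kappa_1\rho^{\gamma_1}(1+\mathcal P_1)$ with $\kappa_1>0$, $\gamma_1\in(1,3)$, and $|\mathcal P_1^{(j)}|\le C\rho^{\gamma_1-1-j}$ for $0\le j\le4$.
* **(P3)** For large $\rho$, $P=\kappa_2\rho^{\gamma}(1+\mathcal P_2)$ with $\kappa_2>0$, $\gamma\in(1,\gamma_1]$, and $|\mathcal P_2^{(j)}|\le C\rho^{-\epsilon-j}$ for $0\le j\le4$ and some $\epsilon>0$.

This class contains the polytropic gases and the white dwarf law, for which $(\gamma_1,\gamma)=(\frac53,\frac43)$.

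Extending [3], the authors of [4] constructed global spherically symmetric finite-energy solutions if $\gamma>\frac43$, or if $\frac65<\gamma\le\frac43$ and the mass $M$ is below a critical mass $M_{\rm c}$. No delta measure forms at the origin in these solutions. They identify the formation of such a measure as a basic problem for (1.1), and they ask whether $M_{\rm c}$ is optimal. See also Cheng–Cheng–Lin [6].

Outside this regime, several collapsing solutions are known. For polytropes there are the homologous solutions of Goldreich–Weber [9] for $\gamma=\frac43$, the dust-like solutions of Guo–Hadžić–Jang [11] for $1<\gamma<\frac43$, and the self-similar solutions of [12, 13]. Recently, G. Chen and Z. Lin [2] constructed completely collapsing white dwarfs with masses slightly above the Chandrasekhar limit. All of these are specially prepared classical solutions. The only nonlinear stability theorem for gravitational collapse with pressure that we know is that of Guo–Hadžić–Jang–Schrecker [14]. It concerns smooth radial perturbations of the isothermal Larson–Penston solution, in which no mass is concentrated at the blow-up time.

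It has thus remained unclear whether a point mass forms for any open set of data. There are two obstacles. The virial identity gives no collapse criterion, because the kinetic energy enters it with the wrong sign. Also, contraction amplifies sound waves (cf. [2]), so that perturbed solutions must be expected to develop shocks.

The purpose of this paper is to prove stable formation of a point mass for all $1<\gamma\le\frac43$, in the class of entropy solutions. The collapsing object is a thin shell held together by its own gravity. Its geometry resembles that of the collapsing rings for the Schrödinger and Keller–Segel equations [7, 19]. Self-similar gas flows with central voids appear in the astrophysical literature [17].

A formal computation with adiabatic invariants shows that, in a shell of radius $R$, the ratio of the acoustic energy to the binding energy of the layer grows like $R^{4-6/\gamma}$ as $R\to0$. Hence stability cannot be expected from linear theory. We prove instead that shocks stop the growth. The proof is a compactness and rigidity argument in the spirit of [18], and it has three parts:

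* Rescale a shell that is much thicker than hydrostatic balance requires to a planar self-gravitating gas at high Mach number.
* Show that such a gas dissipates almost all of its energy.
* Convert small energy into pointwise bounds, so that no gas escapes into the cavity.

The main difficulty is in the second part. Two streams can be compressed without a shock until their sound speed is comparable with their relative velocity, and then rebound. Thus the limit of vanishing pressure need not be sticky. Without dissipation it is a Vlasov flow whose trajectories may cross. We exclude crossings as follows.

(i) A comparison principle for the Riemann invariants, with nonlocal barriers made of entropy potentials, shows that two velocities can meet only if all intermediate velocities are present in comparable amounts (§6.2).

(ii) If crossings accumulate, they fill an open set, on which the limit density is square integrable. This contradicts a logarithmic gain of integrability (§6.3).

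(iii) An isolated crossing emits a fan with a very dilute edge. No other trajectory can enter this edge, so it falls freely for an arbitrarily long time. This is impossible in a bounded flow (§6.4).

We borrow the exponential entropies from Lax [15], the kinetic description of weak entropies from [5, 16], the interaction identity of Bony and Varadhan in the form used in [10], and a covering argument from Gehring [8].

The main theorems are stated in §2, and the weak entropies are analyzed in §3. In §4 we prove the comparison principle, the interaction estimate, and local existence. The planar problem is treated in §5 and §6, and the main theorems are proved in §7.

**Notation.** We set
$$
c=\sqrt{P'(\rho)},\qquad k=\int_0^\rho\frac{c(y)}y\,dy,\qquad e=\int_0^\rho\frac{P(y)}{y^2}\,dy,\qquad w=u+k,\qquad z=u-k,
$$
and $\theta=\frac{\gamma-1}2$, $\lambda=\frac{3-\gamma}{2(\gamma-1)}$. By $Q_\varrho$ we denote a space-time square of side $2\varrho$. Squares in the same formula are concentric.

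## 2. Mathematical Problem and Main Theorems

For $\mathbf u=u(t,r)\mathbf x/r$ and $r=|\mathbf x|$, system (1.1) becomes
$$
\rho_t+(\rho u)_r+\frac2r\rho u=0,\qquad
(\rho u)_t+(\rho u^2+P)_r+\frac2r\rho u^2+\frac{\mathfrak m\rho}{r^2}=0,\qquad
\mathfrak m=\int_0^r\rho\,y^2dy. \tag{2.1}
$$
For $\psi\in C^\infty(\mathbb R)$, the weak entropy $\eta^\psi(\rho,u)$ is the solution of $\eta_{\rho\rho}=k'(\rho)^2\eta_{uu}$ with $\eta=0$ and $\eta_\rho=\psi(u)$ at $\rho=0$. Its flux is denoted by $q^\psi$. Both depend only on the values of $\psi$ on $[z,w]$; see [5] and [4, §4.2]. Convexity always refers to the variables $(\rho,\rho u)$.

**Definition 2.1.** A measurable pair $(\rho,u)$ with $\rho\ge0$ is an *entropy solution* on $[0,T)$ with data $(\rho_0,u_0)$ if:

(i) For each $T'<T$, it is bounded for $t\le T'$, and $\rho$ vanishes there for $r$ outside a compact subset of $(0,\infty)$.

(ii) For every convex weak entropy pair and every $0\le\varphi\in C_c^1([0,T)\times(0,\infty))$,
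$$
\iint\Big(\eta\varphi_t+q\varphi_r-\Big(\frac{2u}r\rho\eta_\rho+\frac{\mathfrak m}{r^2}\eta_u\Big)\varphi\Big)dr\,dt+\int\eta(\rho_0,u_0)\varphi(0,r)\,dr\ge0 .
$$

The solution is *maximal* if it has no extension to a longer interval. A time is *regular* if it is $0$ or a Lebesgue point of $t\mapsto(\rho,\rho u)(t)\in L^1$.

The choices $\psi(\xi)=\pm1,\pm\xi$ give (2.1), and $\psi=\xi^2/2$ gives the local energy inequality. Almost every time is regular. We do not assume uniqueness.

Let $\mu=\int\rho\,r^2dr=M/4\pi>0$. The mean radius and the mean velocity are
$$
R(t)=\frac1\mu\int\rho\,r^3dr,\qquad \dot R(t)=\frac1\mu\int\rho u\,r^2dr .
$$
At a regular time, let $\varepsilon(t)$ be the smallest $\varepsilon$ such that
$$
|r-R|\le\varepsilon R,\qquad \big(|u-\dot R|+k(\rho)\big)^2\le\varepsilon\,\frac\mu R\qquad\text{a.e. on }\{\rho(t,\cdot)>0\}. \tag{2.2}
$$
Smallness of $\varepsilon$ means that the gas lies in a thin shell, and that its internal velocities and sound speed are small compared with the escape speed. The relative thickness of a shell in hydrostatic balance is of order
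$$
\varepsilon_*(R)=\mu^{1-2/\gamma}R^{4/\gamma-3}.
$$

**Theorem 2.1 (Stable collapse to a point mass).** *Let $P$ satisfy (P1)–(P3) with $1<\gamma\le\frac43$. There exist $\varepsilon_0,C>0$, depending only on $P$, with the following property. Let $(\rho_0,u_0)$ be measurable data, $R_0=R(0)$, and*
$$
\varepsilon(0)<\varepsilon_0,\qquad |\dot R(0)|<\tfrac12\sqrt{\mu/R_0},\qquad R_0^3<\mu. \tag{2.3}
$$
*Then entropy solutions exist, and each extends to a maximal one. Every maximal entropy solution has a finite life span $T$ and satisfies:*

*(i) $\varepsilon(t)\le C\varepsilon(0)$ at all regular times, and $R(t)\to0$ as $t\to T$. Hence the support shrinks to the origin and*
$$
\rho(t,|\mathbf x|)\,d\mathbf x\ \rightharpoonup\ M\delta_{\mathbf 0}\qquad\text{as }t\to T .
$$
*Moreover, $|T/T_{\rm ff}-1|\le C\varepsilon(0)$, where $T_{\rm ff}$ is the collapse time for $\ddot R=-\mu/(2R^2)$ with the same initial values.*

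*(ii) At all regular times close to $T$,*
$$
C^{-1}\le\frac{\varepsilon(t)}{\varepsilon_*(R(t))}\le C,\qquad
C^{-1}\le\frac{R(t)^4}{\mu^2}\,\|\rho(t)\|_{L^\infty}^\gamma\le C .
$$

*(iii) $R(t)=(1+\delta(t))(9\mu/4)^{1/3}(T-t)^{2/3}$, where, as $t\to T$, $\delta(t)\to0$ if $\gamma<\frac43$ and $\limsup|\delta(t)|\le C\mu^{-1/2}$ if $\gamma=\frac43$. In particular, $\|\rho(t)\|_{L^\infty}$ is of exact order $(T-t)^{-8/(3\gamma)}$.*

The theorem follows by iterating the next result.

**Theorem 2.2 (Contraction of the relative thickness).** *Let $P$ be as in Theorem 2.1. There exist $L,N,C\ge1$, depending only on $P$, with the following property. Let an entropy solution on $[0,T)$, a regular time $t_0$, and a number $\varepsilon$ satisfy*
$$
\max\{\varepsilon(t_0),N\varepsilon_*(R)\}\le\varepsilon\le N^{-1},\qquad R^3\le8\mu,\qquad \dot R^2\le4\mu/R\qquad\text{at }t=t_0, \tag{2.4}
$$
*and set $\tau=(\varepsilon R(t_0)^3/\mu)^{1/2}$. Then:*

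*(i) $\varepsilon(t)\le C\varepsilon$ and $|R(t)/R(t_0)-1|\le\frac1{10}$ at all regular times $t\in[t_0,t_0+L\tau]\cap[0,T)$.*

*(ii) If $T>t_0+L\tau$, then $\varepsilon(t_1)\le\varepsilon/2$ at some regular time $t_1\in[t_0+\tau,t_0+L\tau]$.*

**Remark 2.1.** A uniform shell at rest in $\{|r-\bar R|\le\varepsilon_0\bar R/4\}$ satisfies (2.3) once $2\bar R^3<\mu$ and $\varepsilon_*(\bar R)$ is small enough. So do all data in this annulus that are close to it in $L^\infty$. Condition (2.3) also admits smooth data and data with a physical vacuum boundary. Stable collapse therefore occurs for every mass if $\gamma<\frac43$, and for every sufficiently large mass if $\gamma=\frac43$. The range of $\gamma$ is sharp, since the energy inequality excludes concentration if $\gamma>\frac43$.

**Remark 2.2.** For $P=\kappa\rho^\gamma$, scaling removes the last condition in (2.3). The uniform shells above have internal energy $E_0$ proportional to $M^\gamma\bar R^{3-3\gamma}$. For $\frac65<\gamma<\frac43$, they give collapse for every pair $(M,E_0)$ with $M\ge CE_0^{-(4-3\gamma)/(5\gamma-6)}$. The critical mass $M_{\rm c}$ of [3, 4] is a constant multiple of the same power of $E_0$. As a criterion against concentration, it is thus optimal up to a constant factor.

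**Remark 2.3.** The cavity and the symmetry are both used in the proof. We make no claim about stars with a filled center or about nonradial perturbations. The constant $\varepsilon_0$ comes from a compactness argument and is not explicit.

## 3. Entropy Analysis: Weak Entropy Pairs

Set $Z=\rho c$ and $p=P/Z$, and regard all functions of $\rho$ as functions of $k$. Then $Zp=\int_0^kZ$ and $e_k=p$. We write
$$
\eta^\psi=\rho g,\qquad q^\psi=\rho(ug+ch).
$$
The equations for an entropy pair become
$$
h_u=g_k,\qquad (Zh)_k=Zg_u,\qquad (g,h)|_{k=0}=(\psi(u),0). \tag{3.1}
$$
For $\psi=1,\ \xi,\ \xi^2/2$, the pairs $(g,h)$ are $(1,0)$, $(u,p)$, and $(g^*,up)$ with $g^*=\frac12u^2+e$. We put $\eta^*=\rho g^*$. For $\psi=e^{a\xi}$, $a\in\mathbb C$, the pair is $e^{au}(G_a(k),H_a(k))$, where
$$
G_a=1+a\int_0^kH_a,\qquad H_a=\frac aZ\int_0^kZG_a . \tag{3.2}
$$
For $\psi\in C_c^\infty(\mathbb R)$, it is the Fourier superposition of the pairs with $a=i\omega$, $\omega\in\mathbb R$.

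The entropy $\eta^\psi$ is convex if and only if $g$ is convex in $(1/\rho,u)$. By (3.1), this means that
$$
g_{uu}\ge|g_{uk}| . \tag{3.3}
$$

By the law *rescaled by $V$* we mean that $u,k,c,p$ are measured in units of $V$ and $e$ in units of $V^2$. Then $Z(k)$ is replaced by $Z(Vk)$ in (3.1)–(3.2).

**Lemma 3.1.** *The function $Z$ is increasing. With positive constants independent of $V$,*
$$
C^{-1}k\le c\le Ck,\qquad C^{-1}k\le p\le k,\qquad g^*-up\ge c_0(|u|+k)^2 .
$$
*As $V\to\infty$, the rescaled quantities satisfy $c\to\theta k$, $\ \rho/\rho|_{k=1}\to k^{1/\theta}$, and $Z/Z|_{k=1}\to k^{2\lambda+2}$, uniformly for bounded $k\ge0$.*

**Proof.** We have $Z_k/Z=(2P'+\rho P'')/(2cP')>0$, so that $p\le k$. The ratios $c/k$, $p/k$, and $kZ_k/Z$ are continuous and positive. By (P2)–(P3), they have positive limits at $0$ and at $\infty$. Since $(e-\frac12p^2)_k=p^2Z_k/Z\ge k/C$,
$$
g^*-up=\tfrac12(u-p)^2+e-\tfrac12p^2\ge c_0(|u|+k)^2 .
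$$
The limits follow from (P3). $\square$

Let $\varpi$ be the probability measure on $[-1,1]$ with density proportional to $(1-\sigma^2)^\lambda$. For $z<w$, let $\pi_{z,w}$ be the probability measure with density
$$
\pi_{z,w}(\xi)=C_\lambda\,\frac{(w-\xi)_+^{\lambda+1}(\xi-z)_+^{\lambda}}{(w-z)^{2\lambda+2}}, \tag{3.4}
$$
and let $\pi_{w,w}=\delta_w$.

**Lemma 3.2.** *(i) For $a>0$, we have $0\le H_a\le G_a\le e^{ak}$, and the corresponding entropy is convex. For a fixed law, $a^{-1}\log G_a\to k$ and $c\,(1-H_a/G_a)\to0$ as $a\to\infty$, uniformly for bounded $k$.*

*(ii) For $a=i\omega$, the functions $G=G_{i\omega}$ and $\tilde H=-iH_{i\omega}$ are real, and*
$$
G^2+\tilde H^2\le1,\qquad |\tilde H|\le|\omega|p,\qquad |G-1|\le\omega^2k^2,\qquad |\tilde H-\omega p|\le|\omega|^3k^2p .
$$
*If $\psi$ is $\cos\omega\xi$, $\sin\omega\xi$, or belongs to $C_c^\infty$, then $C_\psi\eta^*\pm\eta^\psi$ are convex and*
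$$
|g-\psi(u)|+|g_u-\psi'(u)|+|g_k|+|h|\le C_\psi k,
$$
*with $C_\psi$ independent of $V$.*

*(iii) As $V\to\infty$, uniformly on bounded sets of states,*
$$
(G_{i\omega},H_{i\omega})\to\int(1,\sigma)e^{i\omega k\sigma}d\varpi(\sigma),\qquad
g-h\to\int\psi\,d\pi_{z,w}\quad\text{for }\psi\in C_c^\infty .
$$

**Proof.** (i) By (3.2), $G_a,H_a\ge0$ and $(G_a-H_a)_k\ge-a(G_a-H_a)$. This gives the bounds and (3.3). The ratio $y=H_a/G_a$ satisfies $(1-y)_k\le-a(1-y)+Z_k/Z$, so $y\to1$ locally uniformly in $k>0$. Since $\log G_a=a\int_0^ky$, both limits follow.

(ii) We have $(G^2+\tilde H^2)_k=-2\tilde H^2Z_k/Z\le0$. The next three bounds follow in turn from (3.2). Integration against $\hat\psi$ gives the estimates for $(g,h)$, and also $|g_{uu}|+|g_{uk}|\le C_\psi$. Since $g^*_{uu}=1$ and $g^*_{uk}=0$, the convexity follows from (3.3).

(iii) The kernel $Z(k')/Z(k)$, $k'\le k$, of the Volterra system (3.2) is bounded by $1$ and tends to $(k'/k)^{2\lambda+2}$. Hence the solutions converge to that of the limit system. An integration by parts shows that the stated integrals solve this system. Finally, $\pi_{z,w}$ is the image of $(1-\sigma)\,d\varpi$ under $\sigma\mapsto u+k\sigma$. $\square$

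## 4. Comparison Principle and Local Existence

We consider bounded states with compact spatial support that satisfy, for all pairs (3.1),
$$
(\ell g)_t+\big(\ell(ug+ch)\big)_x=\ell\,(\beta_1g_u+\beta_2\,cg_k+\beta_3\,ch)-\mathcal D^\psi,\qquad
\mathcal D^\psi\ge0\ \text{ if }\eta^\psi\text{ is convex}. \tag{4.1}
$$
Here $\ell$ is $\rho$ times a positive continuous weight, and the $\beta_i$ are bounded. Initial data are included as in Definition 2.1.

An entropy solution of (2.1) satisfies (4.1) with
$$
x=r,\qquad \ell=r^2\rho,\qquad (\beta_1,\beta_2,\beta_3)=(-\mathfrak m/r^2,\,-2u/r,\,2/r).
$$
The planar Euler equations correspond to $\ell=\rho$ and $\beta_i=0$.

Let $\mathcal D^*$ be the energy dissipation measure. For $\psi$ as in Lemma 3.2(ii), we have $|\mathcal D^\psi|\le C_\psi\mathcal D^*$. Since $\ell_t+(\ell u)_x=0$, mass travels with speed at most $\sup|u|$. The form of (4.1) is invariant under the reflection $(x,u)\mapsto(-x,-u)$, which exchanges $w$ and $-z$.

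**Lemma 4.1 (Comparison principle).** *Let $W(t,x)$ be locally bounded, with $W_x\in L^\infty$ and $W_t\ge\mathsf b$ in distributions for some $\mathsf b\in L^\infty$. Write $\partial_+W=\mathsf b+(u+c)W_x$, and assume that*
$$
\partial_+W\ge\beta_1+\beta_2c\qquad\text{a.e. on }\{\ell>0,\ w>W\}.
$$
*Then $\operatorname{ess\,sup}_{\ell(t,\cdot)>0}(w-W)_+$ is nonincreasing on the set of regular times at which $W$ is continuous.*

**Proof.** Let $t_1<t_2$ be such times. After adding a nonnegative constant to $W$, we may assume that $w\le W$ at $t_1$. Set
$$
I(t)=\int\ell\,e^{a(u-W)}G_a\,dx,\qquad y=H_a/G_a .
$$
Test (4.1) for $\psi=e^{a\xi}$ with $e^{-aW}$, first mollifying $W$. This gives
$$
I'\le\int\ell\,e^{a(u-W)}G_a\Big(a\big(\beta_1+\beta_2cy-\mathsf b-(u+cy)W_x\big)+\beta_3cy\Big)dx .
$$
On $\{w>W\}$, the bracket is at most $o(a)$ as $a\to\infty$, by Lemma 3.2(i). On $\{w\le W\}$, the integrand is at most $Ca\ell$. Thus $I'\le o(a)I+Ca$, and $I(t_2)\le e^{o(a)}$. Since $G_a\ge e^{ak-o(a)}$, it follows that $w\le W$ a.e. on $\{\ell>0\}$ at $t_2$. $\square$

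The barriers used below are continuous at regular times, apart from countably many.

Fix a smooth nonincreasing function $\vartheta$ on $[0,1]$ that equals $1$ near $0$ and vanishes near $1$. Put
$$
v^\varrho(t,x)=-\int_0^1\vartheta'(y)\,v(t,x+\varrho y)\,dy .
$$

**Lemma 4.2 (Interaction estimate).** *For $i=1,2$, let $|\eta_i|,|q_i|\le\ell$, and let $\Xi_i=\partial_t\eta_i+\partial_xq_i$ be a locally finite measure. Let $\varphi\in C_c^1$ with $|\varphi|\le1$. Denote by $U$ the $2\varrho$-neighborhood of its support, and set $\mathsf m=\operatorname{ess\,sup}_{(t,x)\in U}\int_x^{x+\varrho}\ell\,dy$. Then*
$$
\Big|\iint\varphi\,(\eta_1q_2-q_1\eta_2)-\iint\varphi\,(\eta_1q_2^\varrho-q_1\eta_2^\varrho)\Big|
\le\mathsf m\Big(\iint\ell\,(|\varphi_t|+|\varphi_x|)+|\Xi_1|(U)+|\Xi_2|(U)\Big).
$$

**Proof.** By mollification, we may assume that all functions are smooth. The function $\Psi=\int_0^\varrho\vartheta(y/\varrho)\eta_2(t,x+y)\,dy$ satisfies $|\Psi|\le\mathsf m$ and
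$$
\Psi_x=\eta_2^\varrho-\eta_2,\qquad \Psi_t=q_2-q_2^\varrho+\int_0^\varrho\vartheta(y/\varrho)\,\Xi_2(t,x+y)\,dy .
$$
Test the equation for $(\eta_1,q_1)$ with $\varphi\Psi$, and use Fubini's theorem in the term containing $\Xi_2$. $\square$

For local existence we use two published results on the planar Euler equations under (P1)–(P3).

**(A)** For bounded measurable data $(\rho_0,u_0)$, there is a global bounded solution that satisfies the entropy inequality, with the initial data, for every convex weak entropy [5].

**(B)** Suppose that $\rho^{\gamma+1}+\rho|u|^3$ is bounded in $L^1_{\rm loc}$ along a sequence. Suppose also that $\eta^\psi_t+q^\psi_x$ is compact in $W^{-1,1}_{\rm loc}$ for each $\psi\in C_c^\infty$. Then a subsequence of $(\rho,\rho u)$ converges in $L^1_{\rm loc}$ [4, Theorem 2.2].

**Lemma 4.3 (Local existence and continuation).** *Let $B>1$. If $|u_0|+k(\rho_0)\le B$ and $\operatorname{supp}\rho_0\subset[B^{-1},B]$, then an entropy solution exists on $[0,T_B)$ for some $T_B>0$. An entropy solution that satisfies such bounds uniformly on a finite interval $[0,T)$ is not maximal.*

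**Proof.** On each interval $(j\delta,(j+1)\delta)$, solve the planar equations by (A). Take the weak trace at the end of the interval, and replace it by
$$
(\rho e^{-2\delta u/r},\ u-\delta\mathfrak m/r^2).
$$
By Lemma 4.1, the first operation does not increase $\sup(|u|+k)$. As long as the bounds hold with $2B$ in place of $B$, the second operation increases it by at most $C_B\delta$. Hence the approximations $U^\delta=(\rho^\delta,\rho^\delta u^\delta)$ obey these bounds up to a time $T_B$ independent of $\delta$.

The second operation changes each weak entropy by $-\delta(\frac{2u}r\rho\eta_\rho+\frac{\mathfrak m}{r^2}\eta_u)+o(\delta)$, uniformly. Convex entropies do not increase under weak limits. Therefore the energy dissipation is bounded independently of $\delta$. By Lemma 3.2(ii), $\eta^\psi_t+q^\psi_r$ is bounded in measures for $\psi\in C_c^\infty$. By (B), $U^\delta\to U$ in $L^1$ along a subsequence.

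Let $\tilde U^\delta$ be equal, on each time interval, to the weak trace at its end. Then $\tilde U^\delta\rightharpoonup U$, and $\int\eta^*(\tilde U^\delta)\,dr\le\int\eta^*(U^\delta)\,dr$ for a.e. $t$. Strict convexity of $\eta^*$ gives $\tilde U^\delta\to U$ in $L^1$. The source terms thus converge, and $U$ is an entropy solution.

For the last assertion, restart from the weak trace at time $T$. The concatenation satisfies the entropy inequalities by convexity. $\square$

## 5. Uniform Estimates for the Planar Problem

The following definition collects the properties of rescaled shells, which will be verified in §7.

**Definition 5.1.** Let $I=[0,\infty)$ or $I=\mathbb R$. A *cold sequence* on $I$ is a sequence of solutions $(\ell_n,u_n,k_n)$ of (4.1), for the laws rescaled by $V_n\to\infty$, on time intervals exhausting $I$, such that $\int\ell_n\,dx=1$ and $\int x\ell_n\,dx=0$. With $m_n=\int_{-\infty}^x\ell_n\,dy-\frac12$, we further require the following on $\{\ell_n>0\}$, over each compact time interval:

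* **(C1)** $|x|+|u_n|+k_n$ is bounded uniformly for large $n$.
* **(C2)** $\beta_1+m_n$, $\beta_2$, and $\beta_3$ tend to $0$ uniformly.
* **(C3)** $\ell_n/\Theta_n-k_n^{1/\theta}\to0$ uniformly, for some numbers $\Theta_n\to\infty$.

This class is invariant under reflection and under the scaling $(t,x,u,k)\mapsto(\sqrt\sigma\,t,\sigma x,\sqrt\sigma\,u,\sqrt\sigma\,k)$. We often omit $n$, and we call a time regular if it is regular for all $n$. Two facts will be used repeatedly:
$$
\partial_+m=\ell c,\qquad\qquad \ell c\to\infty\ \text{ uniformly on }\{k\ge\delta\}\ \text{ for each }\delta>0. \tag{5.1}
$$
Define the size and the energy by
$$
S_n(t)=\operatorname*{ess\,sup}_{\ell>0}\max\{|x|,(|u|+k)^2\},\qquad
E_n(t)=\int\ell g^*dx+\frac14\iint|x-y|\,\ell(x)\ell(y)\,dx\,dy .
$$

**Lemma 5.1 (Basic estimates).** *On compact time intervals, for regular times and large $n$,*
$$
E_n(t)+\mathcal D_n^*((0,t)\times\mathbb R)\le E_n(0)+o(1).
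$$
*If $S_n(0)\le1$, then also $S_n(t)\le(1+t)^2$.*

**Proof.** The second term of $E_n$ has derivative $\int\ell um\,dx$. This cancels the source in the energy equation up to $o(1)$. Since $|\beta_1|+|\beta_2c|\le1$, Lemma 4.1 with $W=1+t$ and its reflection give $|u|+k\le1+t$. The bound on $|x|$ follows from the mass equation. $\square$

**Lemma 5.2 (Small energy implies small size).** *For each $\delta>0$ there is $\epsilon=\epsilon(\delta)>0$ with the following property. If a cold sequence satisfies $S_n(0)\le1$ and $E_n(0)\le\epsilon$, then $S_n(t)\le\delta$ at all regular times $t\in[611,612]$, for large $n$.*

**Proof.** Let $A=613$ and $\delta\le\frac1{64}$. On $[0,612]$ we have $|u|+k\le1+t\le A$ and $E_n\le2\epsilon$. We show that $|x|\le26\delta$ and $|u|+k\le55\delta^{1/3}$ on $[611,612]$, which suffices after renaming $\delta$. Lemma 4.1 applies whenever $\partial_+W\ge-m+\frac1{20}$ on $\{w>W\}$. There are three steps.

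**1.** Let $\mathcal E(t,x)=\int_x^\infty\ell g^*dy\le2\epsilon$. The energy inequality and Lemma 3.1 give
$$
\partial_+(-\mathcal E)\ge\ell c\,(g^*-up)-2\sqrt\epsilon\ge c_0\,\ell c\,w^2-2\sqrt\epsilon .
$$
Take
$$
W=\delta+\Big(1-\frac t8\Big)_++4A\Big(\frac12-m\Big)+\frac{4A}{c_0\delta^2}(2\epsilon-\mathcal E).
$$
Where $w>W$, we have $w>\delta$ and $m>\frac14$. There,
$$
\partial_+W\ge-\frac18-\frac{8A\sqrt\epsilon}{c_0\delta^2}\ge-\frac15
$$
for small $\epsilon$. Since $w-W\le9t/8$, Lemma 4.1 gives $w\le W$.

The center of mass is $0$, so $\int|x|\ell\,dx\le8\epsilon$. Hence $\frac12-m\le8\epsilon/\delta$ for $x\ge\delta$. For small $\epsilon$ we conclude that
$$
w\le2\delta,\qquad m\ge\tfrac38\qquad\text{for }t\ge8,\ x\ge\delta .
$$

**2.** For $t\ge8$, take
$$
W=\max\Big\{2\delta-\frac{x-2\delta}{12\delta},\ 2\delta-\frac{t-8}4,\ -1\Big\}+\frac A\delta(2\delta-x)_+ .
$$
By Step 1, $w-W\le(t-8)/4$, and $w>W$ is possible only if $x>2\delta$. There $u+c\le w+o(1)\le3\delta$, so that $\partial_+W\ge-\frac14$. Therefore $w\le W$.

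In particular, $u\le-1$ for $t\ge16$ and $x\ge26\delta$. At $t=16$ the support lies in $\{x\le289\}$. The mass equation then shows that it lies in $\{x\le26\delta\}$ for $t\ge305$. By reflection, $|x|\le26\delta$ for $t\ge305$.

**3.** For $t\ge305$, take
$$
W=\delta^{1/3}(2+m)+\delta^{-2/3}(x+26\delta)+(611-t)_+ .
$$
Initially $W\ge306\ge w$. Where $w>W$, we have $w>\delta^{1/3}$, so one of $u$ and $k$ exceeds $\frac12\delta^{1/3}$. In the first case, $\partial_+W\ge\frac12\delta^{-1/3}-1\ge1$. In the second case, $\partial_+W\ge1$ for large $n$ by (5.1). Thus $w\le W\le55\delta^{1/3}$ for $t\ge611$. Reflection gives the same bound for $-z$. $\square$

## 6. A Liouville Theorem at High Mach Number

**Theorem 6.1.** *Consider a cold sequence on $\mathbb R$ such that $|x|\le A$ and $|u_n|+k_n\le A$ on $\{\ell_n>0\}$, for a fixed $A\ge1$. Assume that $\mathcal D_n^*\to0$ on compact sets. Then, along a subsequence, $E_n(t)\to0$ for a.e. $t$.*

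These hypotheses hold throughout the section. Constants may depend on $A$, and we pass to subsequences freely.

### 6.1. The limit trajectories

The pairs of mass and momentum satisfy $\eta_1q_2-q_1\eta_2=\ell^2cp$, and their sources are bounded by $C\ell$. Since mass travels with speed at most $A$,
$$
\int_{x-\varrho}^{x+\varrho}\ell_n(t,y)\,dy\le\frac1{2\varrho}\iint_{Q_{2A\varrho}(t,x)}\ell_n . \tag{6.1}
$$
Lemma 4.2, with a cutoff function for $Q_\varrho$, therefore gives
$$
\iint_{Q_\varrho}\ell_n^2\,cp\le\frac C{\varrho^2}\Big(\iint_{Q_{C\varrho}}\ell_n\Big)^2\qquad\text{for }0<\varrho\le1 . \tag{6.2}
$$
In particular, $\ell_n^2cp$ is bounded in $L^1_{\rm loc}$. By (C3), $\ell_nk_n\to0$ in $L^1_{\rm loc}$.

Let $f_n(t)=\ell_n(t,x)\,dx\otimes\delta_{u_n(t,x)}(d\xi)$.

**Lemma 6.2.** *There are probability measures $f_t$ on $[-A,A]^2$, weakly continuous in $t$, such that $f_n(t)\rightharpoonup f_t$ and $\int\ell_nk_n\,dx\to0$ for a.e. $t$. Let $\ell_t$ be the $x$-marginal of $f_t$, and let $m(t,\cdot)+\frac12$ be its distribution function. There is a probability measure $\Pi$ on $C^1_{\rm loc}(\mathbb R)$, with compact support $\mathcal T$, such that $f_t$ is the law of $(X(t),\dot X(t))$ for every $t$. Each $X\in\mathcal T$ satisfies $|X|,|\dot X|\le A$ and*
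$$
m(t,X(t)-)\le-\ddot X(t)\le m(t,X(t)+)\qquad\text{for a.e. }t. \tag{6.3}
$$
*In particular, $|\ddot X|\le\frac12$.*

**Proof.** For $\varphi,\psi\in C_c^\infty(\mathbb R)$, the time derivative of $\int\varphi\,\ell_ng\,dx$ is a uniformly bounded function plus a measure that tends to $0$. Helly's theorem and Lemma 3.2(ii) give the convergence and the continuity.

Let $\bar mf$ be the weak limit of $m_nf_n$. Since $m_n$ is monotone in $x$, we have $m(t,x-)\le\bar m\le m(t,x+)$. Passing to the limit in (4.1) and in $m_n\ell_n=\partial_x(m_n^2/2)$, we obtain
$$
\partial_tf+\xi\,\partial_xf=\partial_\xi(\bar mf),\qquad \int\bar m\,f(d\xi)=\partial_x(m^2/2). \tag{6.4}
$$

The superposition principle [1, Theorem 8.2.1] states that a weakly continuous probability solution of a continuity equation with a bounded Borel field is the law of a random integral curve. We apply it on $[-j,j]$ and let $j\to\infty$. Property (6.3) is closed under $C^1_{\rm loc}$ convergence, because $m(t,x+)$ is upper semicontinuous and $m(t,x-)$ is lower semicontinuous in $x$. $\square$

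We call the elements of $\mathcal T$ *trajectories*, and we set
$$
\mathcal V(t,x)=\{\dot X(t):X\in\mathcal T,\ X(t)=x\}=\{\xi:(x,\xi)\in\operatorname{supp}f_t\}.
$$
The graph of $\mathcal V$ is closed. Our aim is to show that no $\mathcal V(t,x)$ contains two points.

### 6.2. The crossing inequality

A characteristic of speed $u+c$ crosses mass at the rate $\ell c$, and it crosses the entropy $\ell g$ at the rate $\ell c\,(g-h)$. By Lemma 3.2(iii), the velocities of the particles that it crosses should be distributed according to a mixture of the measures $\pi_{z,w}$. The next lemma is a rigorous form of this statement.

**Lemma 6.3.** *Let $\xi_0\in\mathcal V(t_0,x_0)$ and $0<\delta\le1$. Let $\psi\in C^\infty(\mathbb R)$ satisfy $\psi\ge0$ on $[\xi_0-3\delta,\infty)$ and*
$$
\int\psi\,d\pi_{z,w}\ge0\qquad\text{whenever }-A\le z\le w\le A,\ \ w\ge\xi_0-\delta .
$$
*Then, for $0<s<\delta/10$,*
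$$
\int_{|x-x_0|\le\delta s/4}\psi_-(\xi)\,df_{t_0}\le\int_{|x-x_0|\le10As}\Big(\psi_+(\xi)+4s\sup_{|\xi'-\xi|\le s}|\psi'(\xi')|\Big)df_{t_0}. \tag{6.5}
$$

**Proof.** Translate $(t_0,x_0)$ to $(0,0)$. We may add a small positive constant to $\psi$ and cut it off outside $[-A-1,A+1]$. Then, by Lemma 3.2(iii), $g\ge h$ on $\{w\ge\xi_0-\delta\}$ for large $n$.

It suffices to treat almost every $s$. We therefore assume that $\pm s$ are regular times of convergence in Lemma 6.2, and that the barriers below are continuous at $\pm s$. Suppose that the left side of (6.5) exceeds the right side by more than $2\zeta$, where $0<\zeta<\delta s/100$. Choose $Y\in\mathcal T$ with $Y(0)=0$ and $\dot Y(0)=\xi_0$. Put $y=Y(s)$, so that $|y-\xi_0s|\le s^2/4$. There are three steps.

**1.** Let $\alpha(x)$ increase smoothly from $0$ to $1$ on $[-9As,-8As]$, with $\alpha'\le2/(As)$. Let $\Xi_n$ be the right side of (4.1). For $|t|\le s$ and $|x|\le8As$, define
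$$
\Psi_n(t,x)=\int_{-\infty}^x\alpha\,\ell g\,dx'-\int_{-s}^t\!\int\alpha'\ell\,(ug+ch)\,dx'dt'+|\Xi_n|\big((-s,t)\times[-9As,9As]\big).
$$
Extend $\Psi_n$ as a constant in $x$ on both sides. For $|x|<8As$, equation (4.1) gives
$$
\partial_x\Psi_n=\ell g,\qquad \partial_t\Psi_n\ge-\ell(ug+ch),\qquad \partial_+\Psi_n=\ell c\,(g-h).
$$

**2.** We claim that, for large $n$,
$$
\Psi_n(s,x_2)-\Psi_n(-s,x_1)\le-\zeta\quad\text{if }\ |x_2-y|\le\zeta,\ \ -8As\le x_1\le y-2(\xi_0-\delta)s+4\zeta . \tag{6.6}
$$
Take any such points $x_{i,n}\to x_i$. The measures $\mathbf 1_{x<x_{1,n}}f_n(-s)$ and $\mathbf 1_{x<x_{2,n}}f_n(s)$ converge to $\iota_1f_{-s}$ and $\iota_2f_s$. Here $0\le\iota_i\le1$, with $\iota_i=1$ for $x<x_i$ and $\iota_i=0$ for $x>x_i$. Evaluate $\iota_1$ and $\iota_2$ on a trajectory at the times $-s$ and $s$, respectively. The upper limit of the difference in (6.6) is at most the $\Pi$-integral of
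$$
\iota_2\,\alpha(X)\psi(\dot X)\big|_{s}-\iota_1\,\alpha(X)\psi(\dot X)\big|_{-s}-\int_{-s}^s\psi(\dot X)\frac d{dt}\alpha(X)\,dt+\frac12\int_{-s}^s|\psi'(\dot X)|\,\mathbf 1_{|X|\le9As}\,dt .
$$
This vanishes if $|X(0)|>10As$. Otherwise, replace $\psi(\dot X(t))$ by $\psi(\dot X(0))$. The variation of $\alpha(X)$ is at most $4$, and $\alpha=1$ wherever $\iota_i<1$. Hence the expression is at most
$$
(\iota_2-\iota_1)\,\psi(\dot X(0))+4s\sup_{|\xi'-\dot X(0)|\le s}|\psi'(\xi')| .
$$
If $\psi(\dot X(0))<0$, then $\dot X(0)<\xi_0-3\delta$. In this case $X(s)-X(-s)<x_2-x_1$, and thus $\iota_2\ge\iota_1$. If also $|X(0)|\le\delta s/4$, then $X(-s)>x_1$ and $X(s)<x_2$, and thus $\iota_2-\iota_1=1$.

The upper limit is therefore at most the right side of (6.5) minus the left side. This proves (6.6).

**3.** Let $\phi$ be smooth and nondecreasing, with $\phi=0$ on $(-\infty,0]$ and $\phi=1$ on $[1,\infty)$. Set
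$$
\Gamma_1=x-y-(\xi_0-\delta)(t-s)+\zeta m_n-2\zeta,\qquad \Gamma_2=y-x+2A(t-s)-\zeta,
$$
$$
\Gamma_3=\Psi_n(t,x)-\max_{|x'-y|\le\zeta}\Psi_n(s,x'),\qquad
W=\xi_0-\frac\delta2+t+3A\sum_{i=1}^3\phi(\Gamma_i/\zeta).
$$
If some $\Gamma_i\ge\zeta$, then $W\ge A\ge w$. By (6.6), this is the case everywhere at $t=-s$.

Where $w>W$, all $\Gamma_i$ are less than $\zeta$, so that $|x|<8As$. Also $w>\xi_0-\frac35\delta$ there. Consequently $\partial_+\Gamma_3\ge0$, and $\partial_+\Gamma_2=2A-u-c\ge0$. Moreover,
$$
\partial_+\Gamma_1=u+c-(\xi_0-\delta)+\zeta\ell c\ge0 .
$$
Indeed, if $k\le\frac25\delta$ then $u\ge\xi_0-\delta$, and otherwise (5.1) applies. Thus $\partial_+W\ge1$, and Lemma 4.1 gives $w\le W$ at $t=s$.

For $t=s$ and $|x-y|\le\zeta$, all $\Gamma_i$ are nonpositive. Hence $u_n\le\xi_0-\frac25\delta<\dot Y(s)$ there, for all large $n$. This contradicts $(y,\dot Y(s))\in\operatorname{supp}f_s$. $\square$

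**Corollary 6.4.** *(i) Let $a<b$. There is $C=C(b-a)$ such that, if $\mathcal V(t,x)$ meets $[b,\infty)$ and $0<s<1/C$, then*
$$
f_t\big([x-s,x+s]\times(-\infty,a]\big)\le C\,f_t\big([x-Cs,x+Cs]\times(a,b)\big).
$$
*The reflected statement also holds.*

*(ii) Each nonempty $\mathcal V(t,x)$ is a closed interval.*

*(iii) Suppose that $\mathcal V(t,x)=[a,b]$ with $a<b$, and let $F=f_t(\{x\}\times\cdot)$. Then $F\le C\Delta^\lambda d\xi$ on $[a,a+\Delta)$ for all small $\Delta>0$.*

**Proof.** Let $\delta=\min\{1,(b-a)/8\}$.

(i) Take a smooth $\phi_0$ that decreases from $1$ to $0$ on $[a+\delta,a+2\delta]$. Take a smooth probability density $\phi_1$ supported in $(a+2\delta,a+3\delta)$. If $w\ge b-\delta$ and $\xi\le\xi'\le a+3\delta$, then (3.4) gives
$$
\pi_{z,w}(\xi)\le(2A/\delta)^{\lambda+1}\pi_{z,w}(\xi').
$$
Thus $\psi=C\phi_1-\phi_0$ is admissible in Lemma 6.3 for large $C$. The integrand on the right side of (6.5) is bounded and supported in $(a,b)$.

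(ii) Let $s\to0$ in (i). It follows that $\mathcal V(t,x)$ meets every nondegenerate closed interval lying strictly between two of its points. Since it is closed, it is an interval.

(iii) Let $\Delta\le\delta$. Let $\phi$ and $\phi_1$ be smooth probability densities supported in $(a-\Delta,a+\Delta)$ and $(a-2\Delta,a-\Delta)$, respectively, and let $w\ge b-\delta$. By (3.4),
$$
\int\phi\,d\pi_{z,w}\le4^\lambda\int\phi_1\,d\pi_{z,w}\ \ \text{ if }z\le a-3\Delta,\qquad
\int\phi\,d\pi_{z,w}\le C\Delta^\lambda\ \ \text{ if }z>a-3\Delta .
$$
Apply Lemma 6.3 with $\xi_0=b$ and $\psi=C\Delta^\lambda+4^\lambda\phi_1-\phi$, and let $s\to0$. We obtain $\int\psi\,dF\ge0$. Since $F$ vanishes on the support of $\phi_1$, it follows that $\int\phi\,dF\le C\Delta^\lambda$. $\square$

### 6.3. Crossings are isolated

**Lemma 6.5.** *Suppose that $\ell_t(dx)\,dt$ has a density $\ell\in L^2_{\rm loc}(\Omega)$ on an open set $\Omega$. Then $f(t,x,d\xi)$ is a multiple of a Dirac measure for a.e. $(t,x)\in\Omega$.*

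**Proof.** Fix squares $Q\Subset Q'\Subset\Omega$. There are three steps.

**1.** By (6.1) and the Cauchy–Schwarz inequality, the quantity $\mathsf m$ of Lemma 4.2 satisfies $\lim_{\varrho\to0}\limsup_n\mathsf m=0$ on compact subsets of $\Omega$. In that lemma, let first $n\to\infty$ and then $\varrho\to0$. For $\varphi\in C_c^1(\Omega)$ and pairs $(g_i,h_i)$ generated by $\psi_i$, we obtain
$$
\lim_n\iint\varphi\,\ell_n^2\,c\,(g_1h_2-g_2h_1)=\iint\varphi\iint\psi_1(\xi)\psi_2(\xi')(\xi'-\xi)\,f(d\xi)f(d\xi')\,dx\,dt . \tag{6.7}
$$
For $\psi_1=e^{-i\omega\xi}$ and $\psi_2=e^{i\omega\xi}$, this reads
$$
\lim_n\iint\varphi\,\ell_n^2\,2cG\tilde H=\iint\varphi\iint(\xi'-\xi)\sin\big(\omega(\xi'-\xi)\big)\,f(d\xi)f(d\xi')\,dx\,dt . \tag{6.8}
$$

**2.** Given $\delta>0$, choose an odd function $K\in C_c^\infty$ with $K(v)=v/(v^2+\delta^2)$ for $|v|\le2A$. Write $K(v)=\int\sin(\omega v)\hat K(\omega)\,d\omega$, and integrate (6.8) against $\hat K$. This is allowed because $|G\tilde H|\le|\omega|p$ and (6.2) holds.

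For $\varphi\ge0$, the right side is then at most $\iint\varphi\ell^2$. The integrand on the left is $\varphi\ell_n^2B_n(k)$, where $B_n=2c\int G\tilde H\hat K\,d\omega$. By Lemma 3.2(ii)–(iii),
$$
B_n(k)=2cp\,\big(\delta^{-2}+O_\delta(k^2)\big),\qquad
B_n(k)\to\theta\iint\frac{k^2(\sigma-\sigma')^2}{k^2(\sigma-\sigma')^2+\delta^2}\,d\varpi(\sigma)\,d\varpi(\sigma')
$$
uniformly for $k\le A$. We use the first formula for small $k$ and the second for the remaining $k$. They give $B_n\ge C^{-1}\min\{k^2/\delta^2,1\}$ for large $n$, with $C$ independent of $\delta$. Hence
$$
\limsup_n\iint_{Q'}\ell_n^2\min\{k_n^2/\delta^2,1\}\le C_1,\qquad\text{with }C_1\text{ independent of }\delta . \tag{6.9}
$$

**3.** Let $\Lambda$ be large. The average of $\ell_n$ over any $Q_\varrho$ is at most $1/(2\varrho)$. Around each Lebesgue point of $Q\cap\{\ell_n>\Lambda\}$, take the largest square on which the average equals $\Lambda$. Its side is at most $1/\Lambda$, and all larger concentric squares have smaller averages.

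By Vitali's lemma, there are disjoint such squares $Q^i$ whose fivefold enlargements cover these points. They satisfy $\Lambda|Q^i|\le2\iint_{Q^i\cap\{\ell_n>\Lambda/2\}}\ell_n$. Therefore (6.2) gives
$$
\iint_{Q\cap\{\ell_n>\Lambda\}}\ell_n^2\,cp\le C\Lambda^2\sum_i|Q^i|\le C\Lambda\iint_{Q'\cap\{\ell_n>\Lambda/2\}}\ell_n .
$$
Sum this over $\Lambda=2^{-j}\delta^{1/\theta}\Theta_n$, $1\le j\le J$. By (C3), there is $\delta'=\delta'(\delta,J)>0$ such that, for large $n$,
$$
J\iint_{Q\cap\{k_n\ge\delta\}}\ell_n^2\,cp\le C\iint_{Q'\cap\{k_n\ge\delta'\}}\ell_n^2 .
$$
Apply (6.9) with $\delta'$ to the right side, and with $\delta$ to the region $\{k_n<\delta\}$. We find
$$
\limsup_n\iint_Q\ell_n^2\,cp\le C(J^{-1}+\delta^2).
$$
Since $J$ and $\delta$ are arbitrary, the limit is zero. Formula (6.7) with $\psi_1=1$ and $\psi_2=\xi$ now gives $\iint(\xi-\xi')^2f(d\xi)f(d\xi')=0$ a.e. in $Q$. $\square$

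For $\nu>0$, let $\Sigma_\nu$ be the set of points $(t,x)$ at which $\mathcal V(t,x)$ has length at least $\nu$.

**Lemma 6.6.** *For every $\nu>0$, the set $\Sigma_\nu$ has no accumulation point.*

**Proof.** Denote by $\Sigma[a,b]$ the closed set on which $\mathcal V\supset[a,b]$. There are three steps.

**1.** *If $a<b$, then $\Sigma[a,b]$ has empty interior.* Suppose that it contains an open square $\Omega$. Take two open intervals $B_1,B_2\subset(a,b)$ at positive distance. Corollary 6.4(i) and its reflection give, for $(t,x)\in\Omega$ and small $s$,
$$
\ell_t([x-s,x+s])\le C\,f_t([x-Cs,x+Cs]\times B_i),\qquad i=1,2 . \tag{6.10}
$$
Multiply these two inequalities and integrate over $\Omega$:
$$
\iint_\Omega\Big(\frac{\ell_t([x-s,x+s])}s\Big)^2dx\,dt\le\iint\Big(\frac Cs\int\mathbf 1_{|X-X'|\le Cs}\,|\dot X-\dot X'|^2dt\Big)d\Pi(X)\,d\Pi(X') .
$$
The time integral is over a bounded interval. The bracket is bounded independently of $s$, as one sees by differentiating $(\dot X-\dot X')\arctan((X-X')/s)$.

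Hence $\ell\in L^2(\Omega)$. It is not zero, because $\mathcal V$ is nonempty on $\Omega$. By (6.10), $\ell(t,x)\le Cf(t,x,B_i)$ a.e. for $i=1,2$. This contradicts Lemma 6.5.

**2.** *Two crossings produce further crossings.* Let $\mathbf q$ be a point later than the points $\mathbf q_1$ and $\mathbf q_2$ by at most $\sigma$. Suppose that the segment from $\mathbf q_i$ to $\mathbf q$ has slope $\xi_i\in\mathcal V(\mathbf q_i)$, and that $\xi_2-\xi_1\ge\nu'\ge10\sigma$.

Take trajectories leaving $\mathbf q_i$ with velocity $\xi_i$. At the time of $\mathbf q$, they are within $\sigma^2/4$ of $\mathbf q$, and their velocities have changed by at most $\sigma/2$. They therefore meet at a point within $C\sigma^2/\nu'$ of $\mathbf q$. By Corollary 6.4(ii), this point belongs to $\Sigma[\xi_1+\sigma,\xi_2-\sigma]$.

**3.** Suppose that distinct points $\mathbf q_j\in\Sigma_\nu$ converge to $\mathbf q_0$, and let $\varrho_j=|\mathbf q_j-\mathbf q_0|$. Along a subsequence, all these points and $\mathbf q_0$ lie in one set $\Sigma[a,b]$ with $a<b$, and $(\mathbf q_j-\mathbf q_0)/\varrho_j\to\mathbf e$.

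Choose a point far in the future such that the segments to it from $0$ and from $\mathbf e$ have different slopes in $(a,b)$. The same holds on a small square around this point. By Step 2, there are fixed $a_0<b_0$ and, for large $j$, a square of side $\varrho_j/C$ in which $\Sigma[a_0,b_0]$ is $C\varrho_j^2$-dense. Here *$d$-dense* means that every point of the square is within distance $d$ of the set.

Now let $\Sigma[a',b']$ be $d$-dense in a square, where $b'-a'\ge(b_0-a_0)/2$ and $d$ is small. Let $\mathbf q$ lie in the square at distance at least $Cd^{2/3}$ from its boundary. Go back from $\mathbf q$ for the time $d^{2/3}$ along the lines of slopes $a'+Cd^{1/3}$ and $b'-Cd^{1/3}$. Choose $\mathbf q_1,\mathbf q_2\in\Sigma[a',b']$ within distance $d$ of the two end points. For large $C$, the segments from these points to $\mathbf q$ have slopes in $[a',b']$.

Step 2 then shows that $\Sigma[a'+C'd^{1/3},\,b'-C'd^{1/3}]$ is $C'd^{4/3}$-dense in the smaller square. Iterate this, starting from $d=C\varrho_j^2$. In total, the square shrinks by $O(\varrho_j^{4/3})$ and the velocity interval by $O(\varrho_j^{2/3})$. For large $j$, some closed set $\Sigma[a'',b'']$ with $a''<b''$ is thus dense in a square. This contradicts Step 1. $\square$

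### 6.4. There are no crossings

**Lemma 6.7.** *No set $\mathcal V(t,x)$ contains two points.*

**Proof.** Suppose, after a translation, that $\mathcal V(0,0)=[a,b]$ with $a<b$. If a trajectory $X$ satisfies $X(0)=0$, we call $\dot X(0)$ its *label*. Other trajectories have no label. A label is *free up to time $t$* if the trajectories with this label meet, during $(0,t]$, only trajectories with the same label. There are three steps.

**1.** Let $|X(0)|$ be small. Then $\dot X(0)$ differs by at least $(b-a)/2$ from $a$ or from $b$. So $X$ meets a trajectory with that label at a point of $\Sigma_{(b-a)/4}$ close to $(0,0)$. By Lemma 6.6, this point is $(0,0)$. Hence there is $\varrho>0$ such that $|X(0)|\le\varrho$ implies $X(0)=0$.

It follows that $F=f_0(\{0\}\times\cdot)$ has support $[a,b]$, and so $m(0,0-)<m(0,0+)$. After a reflection, we may assume that $m_0=m(0,0-)\ne0$. Set $T_*=5A/|m_0|$. By Corollary 6.4(iii), there is an interval $J=[a,a+\Delta)$ such that
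$$
F\le\frac{d\xi}{3T_*}\ \text{ on }J,\qquad F(J)\le\frac{|m_0|}2 .
$$
If $\xi\in J$ is free up to time $t\le T_*$, then (6.3) shows that its trajectories coincide on $[0,t]$ with the parabola
$$
X_\xi(t)=\xi t-\tfrac12\big(m_0+F([a,\xi))\big)t^2 .
$$
These parabolas depend continuously on $\xi$. For $\xi<\xi'$ in $J$ and $t\le T_*$,
$$
X_{\xi'}(t)-X_\xi(t)\ge\tfrac56(\xi'-\xi)\,t,\qquad \dot X_{\xi'}(t)\ge\dot X_\xi(t). \tag{6.11}
$$
We shall find a label in $J$ that is free up to time $T_*$. Its velocity then changes by at least $|m_0|T_*/2>2A$, which is a contradiction.

**2.** Let $J'\subset J$ be an interval, and let $t\le T_*$. Assume that, during $(0,t]$, each trajectory with label $\xi\in J'$ meets only trajectories with labels within $d$ of $\xi$. *We claim that the labels in $J'$ at distance more than $4d$ from its ends are free up to time $t$.*

Let $X$ have a label $\xi\in J'$ at distance more than $2d$ from the ends. Let it meet $Y$, with label $\xi'$. Consider a trajectory that lies in the closed interval between $X$ and $Y$ at some time in $(0,t]$. Either it has met one of them at a positive time, or it has stayed strictly between them and has a label between $\xi$ and $\xi'$.

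In both cases, its label lies in a fixed subinterval of $J'$ of length at most $3d$. The mass between $X$ and $Y$ is therefore at most $d/T_*$, and (6.3) gives $|\ddot X-\ddot Y|\le d/T_*$. Since $X$ and $Y$ meet by time $T_*$, we obtain $|\xi-\xi'|\le d/2$.

Thus the assumption holds with $d/2$ on the interval shortened by $2d$ at each end. Iteration proves the claim.

**3.** Fix $0<t_1<\min\{\varrho/(2A),\Delta/100\}$. Up to time $t_1$, labeled trajectories meet only labeled trajectories, and their labels differ by at most $t_1$. By Step 2, the labels in $J$ at distance more than $4t_1$ from its ends are free up to time $t_1$.

Put $\nu=\Delta/(20T_*)$. Divide $[t_1,T_*]$ into intervals of small length $s$, and let $d=\nu s$. Suppose that all labels in an interval $J'\subset J$ are free up to a time $t\in[t_1,T_*-s]$. Let $X$ have a label $\xi\in J'$ at distance more than $d$ from the ends. We show that any $Y$ that meets $X$ during $(t,t+s]$ has a label within $d$ of $\xi$.

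If not, $Y(t)$ lies outside $[X_{\xi-d}(t),X_{\xi+d}(t)]$, because this interval is filled by free labels. Say that it lies to the right; the other case is symmetric. By (6.11), $Y(t)-X(t)\ge\frac56t_1\nu s$, and hence
$$
\dot Y-\dot X\le-\tfrac56t_1\nu+s\qquad\text{on }[t,t+s].
$$
Let $X'$ have the label $\xi+d/2$. Then $X'(t)<Y(t)$. For small $s$, (6.11) gives
$$
X'-X\ge\tfrac5{12}t_1\nu s-\tfrac12s^2>0,\qquad \dot X'-\dot X\ge-s\qquad\text{on }[t,t+s].
$$
So $Y$ meets $X'$ strictly before it meets $X$, and both meetings are in $\Sigma_{t_1\nu/2}$. By Lemma 6.6, this set has finitely many points with time in $[0,T_*]$. For small $s$, no two of them have distinct times that differ by at most $s$. This is a contradiction.

By Step 2, the labels in $J'$ at distance more than $5d$ from its ends are free up to time $t+s$. Over all the steps, each end of $J$ moves by at most $4t_1+5\nu T_*<\Delta/2$. Hence some label is free up to time $T_*$. $\square$

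**Proof of Theorem 6.1.** Let $X,Y\in\mathcal T$ satisfy $X<Y$ at some time. While $X<Y$, (6.3) gives
$$
\ddot Y-\ddot X\le-\ell_t((X,Y))\le0 .
$$
A positive concave function can reach zero only with nonzero slope, which Lemma 6.7 forbids. Thus $Y-X$ is positive and concave on $\mathbb R$, hence constant. There is then no mass strictly between $X$ and $Y$ for a.e. $t$. It follows that $\mathcal T$ has at most two elements.

If it has two, with masses $\alpha$ and $1-\alpha$, then (6.4) gives the accelerations $(1-\alpha)/2$ and $-\alpha/2$. This is impossible, since their distance is constant. So there is one trajectory, and it is $X\equiv0$ because the center of mass is $0$. Thus $f_t=\delta_{(0,0)}$. Since $\int\ell_nk_n\,dx\to0$ and $e\le k^2$, we conclude that $E_n(t)\to0$ for a.e. $t$. $\square$

## 7. Collapse of Entropy Solutions

Integrating the momentum equation and using (2.2), we obtain, whenever $\varepsilon(t)\le\frac12$,
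$$
\ddot R=\frac1\mu\int\Big(\frac{2cp}r-\frac{\mathfrak m}{r^2}\Big)\rho\,r^2dr=-\frac\mu{2R^2}\big(1+O(\varepsilon(t))\big). \tag{7.1}
$$

### 7.1. Proof of Theorem 2.2

There are three steps.

**1.** Assume (2.4), and write $\bar R=R(t_0)$. Set
$$
V=\sqrt{\varepsilon\mu/\bar R},\qquad \bar\rho=\frac\mu{\varepsilon\bar R^3},
$$
so that $V\tau=\varepsilon\bar R$. Introduce the variables
$$
t'=\frac{t-t_0}\tau,\qquad x=\frac{r-R(t)}{\varepsilon\bar R},\qquad u'=\frac{u-\dot R(t)}V,\qquad k'=\frac kV,\qquad \ell=\frac{r^2\rho}{\bar R^2\bar\rho}.
$$
Then $\int\ell\,dx=1$, $\int x\ell\,dx=0$, $\mathfrak m=\mu(m+\frac12)$, and $S(0)\le1$.

Convex weak entropies are preserved by translations in $u$. The time-dependent translation by the Lipschitz function $\dot R$ is justified by approximating it with step functions. We obtain (4.1) for the law rescaled by $V$, with
$$
\beta_1=-\Big(m+\frac12\Big)\frac{\bar R^2}{r^2}-\frac{\bar R^2}\mu\ddot R,\qquad
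\beta_2=-\frac{2\tau u}r,\qquad \beta_3=\frac{2\varepsilon\bar R}r .
$$

Fix $L$, and let $\varepsilon$ be small depending on $L$. As long as $t'\le L$ and $S\le2(1+L)^2$, formulas (7.1) and (2.4) give
$$
|R/\bar R-1|+|\beta_1+m|+|\beta_2|+|\beta_3|\le C_L\sqrt\varepsilon . \tag{7.2}
$$
The proof of Lemma 5.1 then improves the bound to $S(t')\le(1+t')^2$. By Definition 2.1(i) and Lemma 4.1, $S$ increases at a locally bounded rate. A continuity argument therefore gives (7.2) and $S(t')\le(1+t')^2$ for all $t'\le L$ in the life span. Since
$$
\varepsilon(t)\le\varepsilon\,S(t')\max\{R/\bar R,\ \bar R/R\}, \tag{7.3}
$$
part (i) holds for every $L$, once $N$ is large depending on $L$.

**2.** Suppose that part (ii) fails for $L=N=n$, for every $n$. Rescale the counterexamples as in Step 1 and drop the primes. By (2.4),
$$
\bar\rho\ge\frac n8,\qquad \frac{V^2}{\bar\rho^{\,\gamma-1}}=\Big(\frac\varepsilon{\varepsilon_*(\bar R)}\Big)^\gamma\ge n^\gamma .
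$$
Hence $V_n\to\infty$. Let $\Theta_n\bar\rho$ be the density at which $k(\rho)=V_n$. Then $\Theta_n\to\infty$ by (P3), and Lemma 3.1 gives (C3). Thus we have a cold sequence on $[0,\infty)$, with $S_n(0)\le1$ and $E_n(0)\le C_0$.

By scaling, Lemmas 5.1 and 5.2 have the following consequence for any fixed $\sigma,\delta>0$ and any regular time $t$:
$$
S_n(t)\le\sigma,\quad E_n(t)\le\epsilon(\delta)\sigma\quad\Longrightarrow\quad S_n\le\delta\sigma\ \text{ on }\ t+\sqrt\sigma\,[611,612] \tag{7.4}
$$
for large $n$. In between, $S_n\le613^2\sigma$.

By Lemma 5.1, $E_n\le2C_0$ on each compact time interval for large $n$. Iterate (7.4) with $\delta=1$ and $\sigma=\max\{1,2C_0/\epsilon(1)\}$. This shows that $S_n\le A:=613^2\sigma$ on each compact time interval, for large $n$. The constant $A$ does not depend on the interval.

**3.** Along a subsequence, the time marginals of $\mathcal D_n^*$ converge on $(0,\infty)$ to a measure $\mathcal D_\infty$ of mass at most $C_0$. Choose $n_j\ge3j$ so large that:

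* $S_{n_j}\le A$ on $[0,3j]$;
* the quantities in (7.2) and (C3) are at most $1/j$ on $[0,3j]$;
* $\mathcal D^*_{n_j}([j,3j]\times\mathbb R)\le\mathcal D_\infty([j,\infty))+1/j$.

Restrict the $n_j$-th solution to $[j,3j]$ and translate time by $2j$. The resulting sequence satisfies the hypotheses of Theorem 6.1. Along a subsequence, its energy tends to $0$ at some regular time.

Apply (7.4) at that time with $\sigma=A$ and $\delta=1/(4A)$. For large $j$, we obtain $S_{n_j}\le\frac14$ at a regular time in $[1,3j]$. By (7.3), the conclusion of part (ii) holds for this solution. This contradiction proves part (ii) for some $L$ and $N$. Enlarging $N$ gives part (i) as well. $\square$

### 7.2. Proof of Theorem 2.1

Entropy solutions exist by Lemma 4.3, and they have maximal extensions by Zorn's lemma. Fix a maximal solution on $[0,T)$. There are four steps.

**1.** Suppose that $\varepsilon(t)\le\frac12$ and $R^3\le8\mu$ at a regular time. By (2.2),
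$$
\|\rho\|_{L^\infty}\ge\frac\mu{5\varepsilon(t)R^3}\ge\frac1{20},\qquad
\|\rho\|_{L^\infty}^{\gamma-1}\le C\,k(\|\rho\|_{L^\infty})^2\le C\varepsilon(t)\frac\mu R . \tag{7.5}
$$
Combining these inequalities gives
$$
\varepsilon_*(R(t))\le C\varepsilon(t). \tag{7.6}
$$

**2.** Let $L$ and $N$ be as in Theorem 2.2. We construct regular times $0=t_0<t_1<\cdots$ such that
$$
\varepsilon(t_j)\le\varepsilon^{(j)}:=\max\{2^{-j}\varepsilon(0),\,N\varepsilon_*(R(t_j))\},\qquad \varepsilon(t)\le C_1\varepsilon(0)\ \text{ on }[0,t_j],
$$
with $C_1$ fixed below.

Suppose that $t_j$ has been found. If $\varepsilon_0$ is small, then (7.1) and (2.3) give $R\le2R_0$ and $\dot R^2\le4\mu/R$ on $[0,t_j]$. Since $1<\gamma\le\frac43$, the exponent $4/\gamma-3$ in $\varepsilon_*$ lies in $[0,1)$. By (7.6) at $t=0$,
$$
\varepsilon^{(j)}\le\max\{\varepsilon(0),2N\varepsilon_*(R_0)\}\le C_2\varepsilon(0)\le N^{-1},
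$$
where $C_2$ does not depend on $C_1$. Thus (2.4) holds at $t_j$ with $\varepsilon=\varepsilon^{(j)}$. Let $\tau_j$ be the corresponding time scale, and take $C_1=CC_2$ with $C$ from Theorem 2.2.

If $T\le t_j+L\tau_j$, then Theorem 2.2(i) and Lemma 4.3 contradict maximality. Hence Theorem 2.2(ii) provides a regular time $t_{j+1}\in[t_j+\tau_j,t_j+L\tau_j]$ with $\varepsilon(t_{j+1})\le\varepsilon^{(j)}/2$. Moreover,
$$
\varepsilon(t)\le C\varepsilon^{(j)},\qquad \tfrac9{10}\le\frac{\varepsilon_*(R(t))}{\varepsilon_*(R(t_j))}\le\tfrac{11}{10}\qquad\text{on }[t_j,t_{j+1}]. \tag{7.7}
$$
In particular, $\varepsilon^{(j)}/2\le\varepsilon^{(j+1)}$. This completes the induction.

**3.** On every $[0,t_j]$ we have $R>0$ and $\ddot R\le-\mu/(16R_0^2)$. Hence the times $t_j$ are bounded, and $\tau_j\to0$. Since $\tau_j^2\ge\varepsilon_*(R(t_j))R(t_j)^3/\mu$, it follows that $R(t_j)\to0$. By Definition 2.1(i), $t_j\to T$.

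Thus $T<\infty$ and $R(t)\to0$, and the support lies in $\{r\le2R(t)\}$. By (7.1), $R$ lies between the solutions of $\ddot R=-(1\pm C\varepsilon(0))\mu/(2R^2)$ with the same initial values. This gives the estimate for $T$ and proves (i).

**4.** By (7.7), $\varepsilon_*(R(t_j))\ge(\frac9{10})^j\varepsilon_*(R_0)$. Therefore $\varepsilon^{(j)}=N\varepsilon_*(R(t_j))$ for large $j$, and $\varepsilon(t)\le C\varepsilon_*(R(t))$ near $T$. Together with (7.5) and (7.6), this proves (ii).

Finally, let $\bar\varepsilon=\limsup_{t\to T}\varepsilon(t)$. By (ii), $\bar\varepsilon=0$ if $\gamma<\frac43$, and $\bar\varepsilon\le C\mu^{-1/2}$ if $\gamma=\frac43$. Near $T$ we have $\dot R<0$. Multiplying (7.1) by $\dot R$ and integrating, we obtain
$$
R\dot R^2=\mu\,\big(1+O(\bar\varepsilon)+o(1)\big)\qquad\text{as }t\to T .
$$
One more integration gives (iii). $\square$
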